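\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,margin=2.6cm]{geometry}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Ac}{\mathscr{A}}
\newcommand{\Bc}{\mathscr{B}}
\newcommand{\Fc}{\mathscr{F}}
\newcommand{\Gc}{\mathscr{G}}
\newcommand{\Hc}{\mathscr{H}}
\newcommand{\Kc}{\mathscr{K}}
\newcommand{\Oc}{\mathscr{O}}
\newcommand{\Uc}{\mathscr{U}}
\newcommand{\Vc}{\mathscr{V}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bY}{\mathbf{Y}}
\DeclareMathOperator{\slem}{sl}

\title{Quasi-attractors and endomorphisms of $\P^k$\\ without attractors}
\author{Claude}
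\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For every $k\geq 2$, we construct an open set of holomorphic endomorphisms of $\P^k$ whose generic element has a quasi-attractor which is not an attracting set. This answers a question of Taflin. When $k\geq 3$, this quasi-attractor is the only minimal one and the map has no attractor at all.
\end{abstract}

\section{Introduction}

Write $\Hc_d$ for the quasi-projective manifold of holomorphic endomorphisms of $\P^k$ of algebraic degree $d\geq2$. Each $f\in\Hc_d$ has a Green current $T$ of bidegree $(1,1)$. The support of $T$ is the set of points near which the iterates of $f$ are not normal, see \cite{Sibony}. A {\it trapping region} is a non-empty open set $U$ such that $f(U)\Subset U$. The compact set $\bigcap_{n\geq0}f^n(U)$ is then an {\it attracting set}, and it is an {\it attractor} if it contains a dense orbit. Besides attracting cycles, there are algebraic and non-algebraic attractors of positive dimension \cite{FW,JW}.

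Suppose that $U$ contains a projective line $L$, avoids a projective subspace $I$ of dimension $k-2$, and is star-shaped about $L$ in the fibres of the projection $\P^k\setminus I\to L$. This is a special case of the hypothesis of Dinh \cite{Dinh}, who associated to $U$ an {\it attracting current} $\tau$. If $R$ is a smooth positive closed $(k-1,k-1)$-form of mass 1 with compact support in $U$, and $\varphi$ is a continuous function, then
\begin{equation}\label{eq_dinh}
d^{-n}(f^n)_*(\varphi R)\longrightarrow\langle R\wedge T,\varphi\rangle\,\tau,
\end{equation}
see \cite[Theorems 1.1 and 4.6]{Dinh}. The probability measure $\nu:=T\wedge\tau$ is mixing and has maximal entropy in $U$. Taflin \cite{Taflin1} later constructed such currents and measures for arbitrary attracting sets.

An attracting set may contain smaller ones, so one would like to shrink it until it is indecomposable. This leads to {\it quasi-attractors}, the intersections of decreasing sequences of attracting sets \cite{Hurley}. They are described by Conley's theory \cite{Conley}, see also \cite{Taflin2}. We say that $M'$ is {\it attainable} from $M$ if, for every $\epsilon>0$, an $\epsilon$-pseudo-orbit of positive length joins $M$ to $M'$. Points which are attainable from each other form the {\it chain recurrence classes}. Minimal quasi-attractors always exist, and they are the classes from which no other class is attainable. Every attractor is one of them.

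For holomorphic maps these sets obey strong restrictions. Forn\ae ss and Weickert \cite{FW} proved that in $\P^2$ at most one minimal quasi-attractor is not an attracting cycle. Taflin \cite{Taflin1,Taflin2} proved in all dimensions that the minimal quasi-attractors form an at most countable family, and that each has finitely many connected components. He also showed that the attracting currents stabilize along any decreasing sequence of attracting sets. In the introduction of \cite{Taflin1} he asked whether the sets themselves stabilize:
\begin{center}
{\it is every quasi-attractor of an endomorphism of $\P^k$ an attracting set?}
\end{center}
The answer is yes for $k=1$, where a proper attracting set is finite. We show that it is no in all other dimensions. Below, {\it generic} means belonging to a residual subset.

\begin{theorem}\label{th_quasi}
Let $k\geq2$. For infinitely many $d$ there are a non-empty open set $\Uc\subset\Hc_d$ and an open set $U$ as above, which is a trapping region for every $f\in\Uc$, with the following properties. The intersection $K_f$ of all the attracting sets containing the support of $\tau$ is a quasi-attractor. For generic $f\in\Uc$, it is not an attracting set. More precisely, every attracting set containing $K_f$ contains infinitely many cycles disjoint from $K_f$, each of which is a chain recurrence class.
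\end{theorem}

From dimension 3 on, we also control all the other attracting sets.

\begin{theorem}\label{th_none}
Assume that $k\geq3$. For every $f\in\Uc$, the set $K_f$ is the unique minimal quasi-attractor of $f$, and the orbit of a generic point of $\P^k$ converges to $K_f$. A generic map $f\in\Uc$ has no attractor.
\end{theorem}

The closest earlier result is due to Bonatti, Li and Yang \cite{BLY}, who found locally generic diffeomorphisms without attractors on real manifolds of dimension at least 3. We borrow their general scheme, in which persistent tangencies create isolated cycles accumulating on a quasi-attractor. Their maps are obtained by smooth surgery on a solenoid with a uniformly expanded direction. In $\P^k$ there is no surgery, the parameter space has finite dimension, and the critical hypersurface crosses every infinite attracting set.

Our maps are close, near the line $L$, to a rational map of large degree built from a Latt\`es map. They contain a tiny copy of a volume expanding H\'enon map with persistent tangencies. We arrange that, in the attracting set of $U$, the points of this copy have no preimages other than those given by the H\'enon map. This isolates the cycles born from the tangencies. When $k\geq3$ we also arrange that a smooth $(2,0)$-form on $U$ is almost multiplied by 2, which prevents $K_f$ from containing attracting cycles. The same role is played by area expansion in the wild attractor of Turaev and Shilnikov \cite{TS}.

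The local part of the proof is a variant of the Newhouse phenomenon \cite{Newhouse}, brought to complex dynamics by Buzzard \cite{Buzzard}, see also Gavosto \cite{Gavosto}. Like Buzzard, we approximate a piecewise model using Runge's theorem. The induction in Lemma \ref{lemma_renorm} follows the ideas of the recurrent compact criterion \cite{MY,AM} and of Biebler's gap lemma \cite{Biebler}. We give full proofs, since our maps are not invertible and need not preserve a surface.

Section \ref{section_henon} treats the H\'enon model, and the endomorphisms are built in Section \ref{section_construction}. Sections \ref{section_quasi} and \ref{section_none} contain the proofs of Theorems \ref{th_quasi} and \ref{th_none}. Section \ref{section_remarks} discusses what remains open. Two estimates on theta functions are proved in Appendix \ref{appendix}. We always use the maximum norm on $\C^n$, and $\D_r$ is the disc of center 0 and radius $r$. A cycle has {\it index $2$} if two of its multipliers have modulus $>1$ and the others have modulus $<1$.


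\section{A family of H\'enon maps}\label{section_henon}

We write the points of $\C^k$ as $(x,y,v)\in\C\times\C\times\C^{k-2}$. Put $\by:=(y,v)$ and $\be:=(1,0)\in\C\times\C^{k-2}$. Fix a large number $\lambda$, depending only on $k$. In this section the constants in $O(\cdot)$ do not depend on $\lambda$.

Let $\rho:=\lambda^{-2/3}$. A {\it symbol} is a point $a\in\rho\Z[i]$ with $|a|\leq2$. Set $\lambda_a:=\lambda$ if ${\rm Re}(a)/\rho$ is even, and $\lambda_a:=4\lambda$ otherwise. Let $D_a$ and $D_*$ be the closed discs of radius $100/\lambda$ centered at $a$ and at $a_*:=\rho/2$. These discs are pairwise disjoint. By Runge's theorem, there are polynomials $P,Q$ such that, for a large integer $m$, the polynomials
$$P_t(x):=P(x)+tQ(x)+(2x/5)^m,\qquad |t|<16,$$
satisfy
\begin{equation}\label{eq_runge}
|P_t-\lambda_a(x-a)|<\lambda^{-2}\ \text{ on }D_a,\qquad
|P_t-\lambda^2(x-a_*)^2-t|<\lambda^{-2}\ \text{ on }D_*,
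\end{equation}
and
\begin{equation}\label{eq_growth}
|P_t(x)|\geq100|x|\quad\text{for }|x|\geq2.9.
\end{equation}
We fix such an $m\geq8$, divisible by 4 and larger than the degrees of $P$ and $Q$. Define
$$h_t(x,y):=(P_t(x)-2y,\,x),\qquad H_t(x,y,v):=(h_t(x,y),0).$$
The H\'enon map $h_t$ has Jacobian 2. Fix $0<\epsilon<\lambda^{-2}$ small enough with respect to this family. A holomorphic map $f:\D_{10}^k\to\C^k$ is {\it $t$-admissible} if $\|f-H_t\|<\epsilon$.

\begin{proposition}\label{prop_local}
Fix an affine chart $\C^k\subset\P^k$ and a connected open set $\Vc\subset\Hc_d$. Assume that each $f\in\Vc$ is $t$-admissible for some $|t|<16$. Assume also that $\Vc$ contains a holomorphic family $(f_t)_{|t|<16}$ with $f_t$ $t$-admissible.
\begin{enumerate}
\item Each $f\in\Vc$ has a fixed point $M_f\in\D_1^k$, depending continuously on $f$, with a multiplier of modulus $>1$. There is a holomorphic function $\sigma_f:\D_4^{k-1}\to\D_3$ such that all orbits starting on the graph $\{x=\sigma_f(\by)\}$ converge to $M_f$.
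\item There is a non-empty open set $\Uc\subset\Vc$ such that, for generic $f\in\Uc$, every neighbourhood of $M_f$ meets infinitely many cycles of index $2$ contained in $\D_{5/2}^k$.
\end{enumerate}
\end{proposition}

The proof occupies the rest of the section. We begin with the multipliers.

\begin{lemma}\label{lemma_multiplier}
Along a cycle of $f\in\Vc$ contained in $\D_3^k$ there is an invariant family of subspaces of dimension $k-2$, contracted by $Df$, on which $\|(\dot x,\dot y)\|\leq C\epsilon\|\dot v\|$. The constant $C$ depends only on the family $(h_t)$ and on $k$. The product of the two remaining multipliers has modulus $>1$.
\end{lemma}
\begin{proof}
Write $Df=(J_{ij})$ in blocks according to $\C^2\times\C^{k-2}$. By Cauchy's estimates, $J_{11}-Dh_t$ and the three other blocks are bounded by a constant times $\epsilon$. If $B':\C^{k-2}\to\C^2$ is linear of norm $\leq1$, the preimage of its graph is the graph of
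$$B=(J_{11}-B'J_{21})^{-1}(B'J_{22}-J_{12}).$$
The map $B'\mapsto B$ is a contraction and $\|B\|\leq C\epsilon$. The fixed point of its composition along the cycle gives the subspaces. On the quotients, $Df$ acts by $J_{11}-B'J_{21}$, whose determinant is close to 2.
\end{proof}

Let $a$ be a symbol and $(x',\by)\in\D_5^k$. By (\ref{eq_runge}) and Rouch\'e's theorem, there is a unique $x\in D_a$ such that $f(x,\by)$ has the form $(x',\by')$. We write $(x,\by')=Z_a(x',\by)$ and $Z_a=(X_a,W_a)$. Then
\begin{equation}\label{eq_cross}
X_a=a+\frac{x'+2y}{\lambda_a}+O(\lambda^{-2}),\qquad W_a=X_a\be+O(\lambda^{-2}).
\end{equation}
On $\overline\D{}_4^k$ these estimates also hold for the first derivatives. So $Z_a$ is $\frac12$-Lipschitz there, with values in $\D_{2.1}^k$.

Consider a word of symbols $\bc=(c_1,\dots,c_l)$. A {\it segment of type $\bc$} is an orbit $(x_i,\by_i)_{0\leq i\leq l}$ in $\D_4^k$ with $x_{i-1}\in D_{c_i}$. Equivalently,
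$$(x_{i-1},\by_i)=Z_{c_i}(x_i,\by_{i-1}),\qquad 1\leq i\leq l.$$
By the contraction principle, there is exactly one such segment with prescribed $(x_l,\by_0)\in\D_4^k$. We write $(x_0,\by_l)=Z_\bc(x_l,\by_0)$. The same equations show that two segments of type $\bc$ are at distance at most $8\cdot2^{-\min(i,l-i)}$ at time $i$.

Let $\Bc^s$ and $\Bc^u$ be the open balls of radius 4 in the Banach spaces of bounded holomorphic maps $\sigma:\D_4^{k-1}\to\C$ and $\gamma:\D_4\to\C^{k-1}$. Numbers and vectors are identified with constant maps. Define the graph transforms
\begin{align*}
(T_a\sigma)(\by)&:=X_a(x',\by),&&\text{where } x'=\sigma(W_a(x',\by)),\\
(T^b\gamma)(x')&:=W_b(x',\by),&&\text{where } \by=\gamma(X_b(x',\by)).
\end{align*}
The implicit equations are solved by contraction. So $T_a$ and $T^b$ are holomorphic self-maps of $\Bc^s$ and $\Bc^u$, depending holomorphically on $f$. The first pulls back the hypersurface $\{x=\sigma(\by)\}$ and the second pushes forward the curve $\{\by=\gamma(x)\}$. From (\ref{eq_cross}) and Cauchy's estimates we get
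\begin{equation}\label{eq_transform}
\begin{aligned}
T_a\sigma&=a+O(\lambda^{-1}),& DT_a(\sigma)\dot\sigma&=\lambda_a^{-1}\big(\dot\sigma(a\be)+O(\lambda^{-1}\|\dot\sigma\|)\big),\\
T^b\gamma&=b\be+O(\lambda^{-1}),\quad& DT^b(\gamma)\dot\gamma&=2\lambda_b^{-1}\big(\dot\gamma_1(b)\be+O(\lambda^{-1}\|\dot\gamma\|)\big),
\end{aligned}
\end{equation}
where $\dot\gamma_1$ is the first coordinate of $\dot\gamma$. In particular, these maps are contractions. By uniqueness of segments, $Z_\bc=(X_\bc,W_\bc)$ satisfies
\begin{equation}\label{eq_word}
X_\bc(x,\cdot)=T_{c_1}\cdots T_{c_l}(x),\qquad W_\bc(\cdot,\by)=T^{c_l}\cdots T^{c_1}(\by).
\end{equation}

We now describe the passage through $D_*$. Let $Z=(X,W):\D_4^k\to\C\times\C^{k-1}$ be holomorphic with $\sup\|Z\|<4$. For $|\xi|<100$ put $x:=a_*+\xi/\lambda$. By contraction, there is a unique $\by\in\D_4^{k-1}$ such that
$$\by=W(x,\by'),\qquad\text{where }(x',\by'):=f(x,\by).$$
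Define $M(\xi):=(x,\by)$ and $\Theta(\xi):=x'-X(x,\by')$. If $f$ is $t$-admissible, then $|\Theta(\xi)-\xi^2-t|\leq13$. Hence $\Theta$ has a unique critical point $\xi_0$ in $\D_{50}$, it is simple, and $|\xi_0|<1$. Put $\Delta_f(Z):=-\Theta(\xi_0)$. This is a holomorphic function of $(f,Z)$, and
\begin{equation}\label{eq_delta}
|\Delta_f(Z)+t|<14.
\end{equation}

\begin{lemma}\label{lemma_double}
Let $\bc$ be a word of length $l$ with $\Delta_f(Z_\bc)=0$. Then $M(\xi_0)$ is a fixed point of $f^{l+1}$ with a multiplier equal to $1$. The orbit of $f(M(\xi_0))$ starts with a segment of type $\bc$.
\end{lemma}
\begin{proof}
We have $f(M(\xi))=(X_\bc(x,\by')+\Theta(\xi),\by')$ and $f^l(X_\bc(x,\by'),\by')=M(\xi)$. Since $\Theta$ has a double zero at $\xi_0$, the map $\xi\mapsto f^{l+1}(M(\xi))-M(\xi)$ vanishes at $\xi_0$ together with its derivative. The derivative of $M$ does not vanish.
\end{proof}

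When $Z(x,\by)=(\sigma(\by),\gamma(x))$ we write $\Delta_f(\sigma,\gamma)$. This number vanishes when the image of the graph of $\gamma$ is tangent to the graph of $\sigma$ at $f(M(\xi_0))$. For $s\in\C^*$, let $\Fc(s)$ be the set of holomorphic functions $\Delta$ on $\Bc^s\times\Bc^u$ which satisfy everywhere
$$\|D_\sigma\Delta\|\leq2,\quad |D_\sigma\Delta\cdot1-1|\leq\lambda^{-1/2},\quad
\|D_\gamma\Delta\|\leq2|s|,\quad |D_\gamma\Delta\cdot\be-s|\leq\lambda^{-1/2}|s|.$$
Since $\xi_0$ is critical, the differential of $\Delta_f$ can be computed with $\xi=\xi_0$ fixed. It equals $\dot\sigma(a_*\be)+2\dot\gamma_1(a_*)$, up to a linear form of norm $O(\lambda^{-1})$. Thus $\Delta_f\in\Fc(2)$.

\begin{lemma}\label{lemma_renorm}
Let $\Delta\in\Fc(s)$.
\begin{enumerate}
\item If $a,b$ are symbols with $\lambda_a=\lambda$, there is a constant $c$, with $\lambda/2\leq|c|\leq2\lambda$, such that $\widetilde\Delta:=c\,\Delta\circ(T_a\times T^b)$ belongs to $\Fc(\tilde s)$, where $\tilde s=(2\lambda/\lambda_b)(1+O(\lambda^{-1/2}))s$.
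\item If $\frac13\leq|s|\sqrt\lambda\leq3$ and $|\Delta(0,0)|\leq1$, we can choose $a,b$ so that $\frac13\leq|\tilde s|\sqrt\lambda\leq3$ and $|\widetilde\Delta(0,0)|\leq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Let $\alpha$ and $\beta$ be the values of $D_\sigma\Delta\cdot1$ and $D_\gamma\Delta\cdot\be$ at $(a,b\be)$. By Cauchy's estimates, these two functions equal $\alpha+O(\lambda^{-1})$ and $\beta+O(\lambda^{-1}|s|)$ on the image of $T_a\times T^b$. Take $c:=\lambda/\alpha$ and $\tilde s:=2\lambda\beta/(\lambda_b\alpha)$. Then (\ref{eq_transform}) gives
$$D_\sigma\widetilde\Delta\cdot\dot\sigma=\dot\sigma(a\be)+O(\lambda^{-1}\|\dot\sigma\|),\qquad
D_\gamma\widetilde\Delta\cdot\dot\gamma=\tilde s\big(\dot\gamma_1(b)+O(\lambda^{-1}\|\dot\gamma\|)\big).$$

2. By Rouch\'e's theorem, $\Delta(x,0)=0$ for some constant $x\in\D_{3/2}$. Choose $a$ with $\lambda_a=\lambda$ and $|a-x|\leq2\rho$. Then $|\Delta(T_a0,0)|=O(\rho)$, which is smaller than $|s|$. By Rouch\'e's theorem again, $\Delta(T_a0,y\be)=0$ for some $y\in\D_{3/2}$. Choose $b$ with $|b-y|\leq2\rho$, taking $\lambda_b=\lambda$ if $|s|\sqrt\lambda\leq1$ and $\lambda_b=4\lambda$ otherwise. Then $\tilde s$ is in the required range, and $|\widetilde\Delta(0,0)|=O(\lambda\rho|s|)=O(\lambda^{-1/6})$.
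\end{proof}

\noindent
{\bf Proof of Proposition \ref{prop_local}.}
Let $M_f$ and $\sigma_f$ be the fixed points of $Z_0$ and $T_0$. Then $M_f$ is fixed by $f$, and the trace of $Df(M_f)$ is $\lambda+O(1)$. Orbits starting on the graph of $\sigma_f$ give arbitrarily long segments of type $(0,\dots,0)$, so they converge to $M_f$. This proves the first assertion.

Choose $j$ with $1\leq2^{1-j}\sqrt\lambda<2$ and define $\Delta^*(f):=\Delta_f\big((T_0)^j0,(T^\rho)^j0\big)$. By (\ref{eq_delta}) and Rouch\'e's theorem, the function $t\mapsto\Delta^*(f_t)$ has a zero. So the open set
$$\Uc:=\{f\in\Vc,\ |\Delta^*(f)|<(2\lambda)^{-j}\}$$
is not empty. Let $\Uc_r$ be the set of $f\in\Uc$ having a cycle of index 2 in $\D_{5/2}^k$ whose distance to $M_f$ is positive and less than $r$. This set is open. By Baire's theorem, it suffices to show that it is dense in $\Uc$ for every $r>0$.

Fix $f\in\Uc$. Apply the first part of Lemma \ref{lemma_renorm} $j$ times to $\Delta_f$, with $(a,b)=(0,\rho)$. Since $\lambda_\rho=4\lambda$ and $j=O(\log\lambda)$, the resulting function satisfies the hypotheses of the second part, which we can then apply indefinitely. We obtain sequences of symbols $(a_n)$ and $(b_n)$ such that
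$$|\Delta_f(T_{a_1}\cdots T_{a_n}0,\ T^{b_1}\cdots T^{b_n}0)|\leq(2/\lambda)^n\qquad\text{for }n\geq j.$$
We keep these sequences and let the map vary. For $g\in\Vc$, the graphs $T_{a_1}\cdots T_{a_n}0$ and $T^{b_1}\cdots T^{b_n}0$ associated to $g$ converge, uniformly in $g$, to limits $\sigma(g)$ and $\gamma(g)$. The holomorphic function $\Delta_\infty(g):=\Delta_g(\sigma(g),\gamma(g))$ vanishes at $f$. By (\ref{eq_delta}), it does not vanish at $f_{15}$.

Consider the word $\bc_n:=(a_1,\dots,a_n,0,\dots,0,b_n,\dots,b_1)$ with $2n$ zeros in the middle. By (\ref{eq_word}), the functions $g\mapsto\Delta_g(Z_{\bc_n})$ converge uniformly to $\Delta_\infty$. Since $\Vc$ is connected, Hurwitz's theorem gives zeros $g_n$ of these functions with $g_n\to f$. Lemma \ref{lemma_double} gives a cycle of $g_n$ in $\D_{5/2}^k$ such that $g_n^{4n+1}$ has the multiplier 1 there. This cycle does not contain $M_{g_n}$, since it visits $D_*\times\C^{k-1}$, and it passes within distance $8\cdot2^{-n}$ of $M_{g_n}$. By Lemma \ref{lemma_multiplier}, one of the other multipliers has modulus $>1$ and the remaining $k-2$ have modulus $<1$.

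Take an irreducible component of the germ of $\{(g,M),\ g^{4n+1}(M)=M\}$ at $g_n$ and at a point of this cycle. Its dimension is $\dim\Hc_d$, and its projection to $\Hc_d$ has finite fibres. The simple multiplier 1 extends to a holomorphic function on it. This function is not constant. Indeed, the maps $g$ such that $g^{4n+1}$ has a fixed point with multiplier 1 form an algebraic subset of $\Hc_d$, and this subset does not contain $[z_0^d:\dots:z_k^d]$. So the multiplier takes values of modulus $>1$ arbitrarily close to $g_n$. For $n$ large, the corresponding maps belong to $\Uc_r$.
\hfill$\square$


\section{Construction of the endomorphisms}\label{section_construction}

From now on the family $(P_t)$ is fixed, $N$ is a large odd integer, and
$$d:=mN^2,\qquad\delta:=1/\log N.$$
The symbols $O(\cdot)$, $o(\cdot)$ and $\asymp$ refer to $N\to\infty$ and are uniform in all other variables.

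Let $\slem:\C\to\P^1$ be the lemniscate sine, defined by $\slem'^{\,2}=1-\slem^4$, $\slem(0)=0$ and $\slem'(0)=1$. This elliptic function of order 2 has periods $(1\pm i)\varpi$, where $\varpi$ is its first positive zero. It is the quotient map by the group $\Gc$ generated by the periods and by $u\mapsto\varpi-u$. Since $N$ is odd, $\slem(Nu)=g(\slem u)$ for a Latt\`es map $g$ of degree $N^2$, whose critical values lie in $\{\pm1,\pm i\}$.

We identify $[z_0:z_1]$ with $\zeta=z_1/z_0$. On the torus, the pull-back of the Fubini-Study form is cohomologous to a constant form. Hence there are $\kappa>0$ and a holomorphic lift $\theta=(\theta_0,\theta_1):\C\to\C^2\setminus\{0\}$ of $\slem$ such that $\|\theta(u)\|e^{-\kappa|u|^2}$ is $\Gc$-invariant. The formula $\|c\,\theta(u)\|_*:=|c|e^{\kappa|u|^2}$ defines a continuous homogeneous function on $\C^2$, comparable to the norm and independent of $N$.

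For $\alpha\in\Gc$ write $\theta\circ\alpha=j_\alpha\theta$, and note that $\alpha'=\pm1$. A function $Q$ on $\C$ is an {\it even section of degree $n$} if $Q\circ\alpha=j_\alpha^nQ$ for all $\alpha$. It is an {\it odd section of degree $n$} if $Q\circ\alpha=\alpha'j_\alpha^nQ$. Holomorphic even sections are exactly the homogeneous polynomials of degree $n$ evaluated at $\theta$, and we identify the two. Estimates on sections always refer to the pointwise norm
$$|Q|_*:=|Q(u)|e^{-n\kappa|u|^2}.$$

If $n=O(N^2)$, then on a disc of center $c$ and radius $O(1/N)$ this norm is comparable to $|Q(u)e^{-n\kappa(2\bar cu-|c|^2)}|$. So the maximum principle and Cauchy's estimates apply on such discs, up to constants. For holomorphic even sections of degrees $n_1,n_2$, the bracket
$$[Q_1,Q_2]:=Q_1Q_2'-(n_2/n_1)Q_1'Q_2$$
is an odd section of degree $n_1+n_2$. It is $O(N)$ if $n_1\asymp n_2\asymp N^2$ and $Q_1,Q_2$ are $O(1)$.

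Define
$$\omega:=[\theta_0,\theta_1]=\theta_0^2\slem',\qquad(p,q)(u):=\theta(Nu),\qquad\omega_N(u):=\omega(Nu).$$
By Liouville's theorem, $(p,q)$ is a homogeneous lift of $g$ evaluated at $\theta$. So $p$ and $q$ are even of degree $N^2$, with $\max(|p|_*,|q|_*)\asymp1$, and
$$[p,q]=N\omega_N,\qquad\omega_N^2=p^4-q^4.$$
The zeros of $\omega$ are simple. They are the points with non-trivial stabilizer in $\Gc$, and they are also zeros of $\omega_N$. By periodicity, $|\omega_N|_*$ and $|q|_*$ are comparable to $N$ times the distance to their zero sets. Put
$$\ell:=N^{-1}|\omega|_*+N^{-2}.$$
This function varies by a bounded factor on discs of radius $O(1/N)$. For fixed $r>0$, the image by $\slem$ of the disc of center $u$ and radius $r/N$ contains a spherical disc of center $\slem u$ and radius $\asymp\ell(u)$.

Let $(e_i)$ be the standard basis of $\C^4$. Introduce the polynomials
$$Y_2:=z_0^3+2z_1^3,\qquad Y_3:=z_0z_1(z_0-z_1),\qquad\psi:=z_0^{m-1}z_1+z_0z_1^{m-1}.$$
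For a vector $Z$ with first two coordinates $z=(z_0,z_1)$, put
$$\bY(Z):=e_0\wedge e_1\wedge\big(Y_2(z)e_2+Y_3(z)e_3\big).$$
Let $\psi_0,\psi_1$ be the partial derivatives of $\psi$. There are homogeneous polynomials $R_0,R_1$ of degree $m-2$ and $R_2$ of degree $m+2$ such that
\begin{equation}\label{eq_bezout}
Y_2(z_0^m,z_1^m)=(z_0^4-z_1^4)\big(R_0z_1^{m-1}\psi_0+R_1z_0^{m-1}\psi_1\big)+(z_0z_1)^{m-1}R_2.
\end{equation}
Indeed, the coefficient of $R_i$ is not divisible by $z_i$, so the equation modulo $z_i^{m-1}$ determines $R_i$ for $i=0,1$. Note that $R_1(1,0)=1$. Below, $\psi$, $\psi_i$ and $R_i$ are evaluated at $(p,q)$ unless another argument is shown.

\begin{lemma}\label{lemma_phi}
There are holomorphic sections $b$, odd of degree $N^2$, and $\phi$, even of degree $d$, which are $O(1)$ and satisfy the following.
\begin{enumerate}
\item The section $S:=R_2-mN^{-1}b\,[q,\phi]$ vanishes on $\{\omega_N=0\}\setminus\{\omega=0\}$.
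\item At a zero $c$ of $q$, the function $\phi/p^m$ equals $0$ if $\slem c=0$ and equals $1$ otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
The zero set of $\omega_N$ is the union of the four sets $C_j:=\{q=i^jp\}$, $1\leq j\leq4$. The function $\theta_1-i^j\theta_0$ has only double zeros. Lemma \ref{lemma_interpolation}, applied to its square root, allows us to prescribe the values of an odd section of degree $N^2$ on any one of the $C_j$. We combine four such sections by successive corrections, as in Donaldson \cite{Donaldson}.

Fix a small $r>0$ and choose $b_1,\dots,b_4$ in turn. On $C_j\setminus\{\omega=0\}$ we require that $|b_j|_*=1$, and that $b_j$ has the same argument as $\sum_{l<j}r^lb_l$ wherever this sum is not zero. On $C_j\cap\{\omega=0\}$ we require $b_j=0$. Such data can be chosen equivariantly, since $\Gc$ acts freely outside $\{\omega=0\}$. The $b_j$ are bounded independently of $N$ and $r$. So for $r$ small, $b:=\sum r^jb_j$ satisfies $|b|_*\geq r^4/2$ on $\{\omega_N=0\}\setminus\{\omega=0\}$.

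We take $\phi:=\omega_N\widehat\phi$ with $\widehat\phi$ odd of degree $(m-2)N^2$. On $\{\omega_N=0\}\setminus\{\omega=0\}$, the first property asks that $\widehat\phi=NR_2/(m\,b\,q\,\omega_N')$. On $\{\omega=0\}$ we ask that $\widehat\phi=0$. On $\{q=0\}$, the second property asks that $\widehat\phi$ be $0$ or $p^m/\omega_N$. These data are odd and $O(1)$. Since $m\geq8$, we conclude by Lemma \ref{lemma_interpolation} applied to $\vartheta=\omega\theta_1$.
\end{proof}

Define $\Gamma:=(p^m,\ q^m,\ \delta\psi+\delta^2\phi,\ 0)$, and define $\Xi=(\Xi_0,\dots,\Xi_3)$ by
\begin{align*}
\Xi_0&:=\frac{\omega}{\delta N}\Big(\frac{m\,b\,p^{m-1}}{\delta}-\omega_NR_0\Big),&
\Xi_1&:=-\frac{\omega\,\omega_NR_1}{\delta N},\\
\Xi_2&:=\frac{\omega}{N}\Big(\frac{b\,\psi_0}{\delta}+\frac{S}{m\,\omega_N}\Big),&
\Xi_3&:=\frac{\omega\,\omega_N\,pq}{mN}\cdot\frac{p^m-q^m}{p^4-q^4}.
\end{align*}

\begin{proposition}\label{prop_wedge}
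The coordinates of $\Gamma$ and of $\Xi$ are homogeneous polynomials of degrees $d$ and $d+2$ respectively. We have $\Xi=O(\delta^{-2}\ell)$ and
$$\Gamma\wedge\Gamma'\wedge\Xi=\omega\,\big(\bY(\Gamma)+O(\delta)\big).$$
\end{proposition}
\begin{proof}
By Lemma \ref{lemma_phi}, $\omega S/\omega_N$ is holomorphic. It is $O(|\omega|_*)$ outside disjoint discs of radius $\asymp1/N$ around the zeros of $\omega_N$. By the maximum principle it is $O(N\ell)$ everywhere. As 4 divides $m$, all coordinates are holomorphic even sections, and the bound on $\Xi$ follows.

By Euler's identity,
\begin{gather*}
[\Gamma_0,\Gamma_1]=mN\omega_N(pq)^{m-1},\qquad
[\Gamma_0,\Gamma_2]=p^{m-1}\big(\delta N\omega_N\psi_1+\delta^2[p,\phi]\big),\\
[\Gamma_1,\Gamma_2]=q^{m-1}\big(-\delta N\omega_N\psi_0+\delta^2[q,\phi]\big).
\end{gather*}
The coefficient of $e_0\wedge e_1\wedge e_2$ in $\Gamma\wedge\Gamma'\wedge\Xi$ is $\Xi_0[\Gamma_1,\Gamma_2]-\Xi_1[\Gamma_0,\Gamma_2]+\Xi_2[\Gamma_0,\Gamma_1]$. The two terms containing $\delta^{-1}b\,\psi_0$ cancel. What remains is $\omega$ times
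$$\omega_N^2\big(R_0q^{m-1}\psi_0+R_1p^{m-1}\psi_1\big)+(pq)^{m-1}\big(S+mN^{-1}b\,[q,\phi]\big)+O(\delta),$$
and this equals $Y_2(p^m,q^m)+O(\delta)$ by (\ref{eq_bezout}). The coefficient of $e_0\wedge e_1\wedge e_3$ is $[\Gamma_0,\Gamma_1]\Xi_3=\omega Y_3(p^m,q^m)$. The last two coefficients are $[\Gamma_i,\Gamma_2]\Xi_3=\omega\,O(\delta)$, for $i=0,1$.
\end{proof}

Fix a smooth function $\chi$ on $\P^1$, equal to 1 near $0,\infty,\pm1,\pm i$ and to 0 near the zeros of $Y_2$. The smooth even sections $\beta_2:=\chi/Y_2$ and $\beta_3:=(1-\chi)/Y_3$ have degree $-3$, are holomorphic near $\{\omega=0\}$, and satisfy
\begin{equation}\label{eq_beta}
\beta_2Y_2+\beta_3Y_3=1.
\end{equation}
By Lemma \ref{lemma_dbar}, the equation $\partial Q_j/\partial\bar u=2\omega^{-2}\Xi\,\partial\beta_j/\partial\bar u$ has an even solution of degree $d-5$ which is $O(\delta^{-2}N^{-2})$. So $V_j:=2\beta_j\Xi-\omega^2Q_j$ is a homogeneous polynomial map of degree $d-1$, and
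\begin{equation}\label{eq_V}
V_j=2\beta_j\Xi+O(\delta^{-2}\ell/N),\qquad V_j=O(\delta^{-2}\ell).
\end{equation}
For $j\geq4$ put $\beta_j:=0$ and $V_j:=0$. We regard $\Gamma$, $\Xi$ and $V_j$ as maps to $\C^{k+1}$, by adding zero coordinates if $k>3$ and by deleting the last coordinate if $k=2$.

Next we insert the polynomials $P_t$. Define $\mu>0$ by $\mu^{m-1}=(2/5)^m/N$. Then $\delta^{-2}/N=o(\mu)$ and $\mu^{1/m}=o(\delta^2)$. Let $\Gamma^t$ be obtained from $\Gamma$ by replacing its coordinate $q^m$ with
$$\frac{\mu}{N}\,p^mP_t\Big(\frac{q}{\mu p}\Big)=q^m+O(\mu).$$

Write the vectors of $\C^{k+1}$ as $Z=(z,w)$ with $w=(w_2,\dots,w_k)$, and put $\|Z\|_*:=\max(\|z\|_*,\|w\|)$. Let $A$ be the linear automorphism which fixes $e_0,e_1$ and satisfies
$$A^{-1}e_j=B^j(e_0-e_1+e_2+\dots+e_j),\qquad 2\leq j\leq k,$$
where $B$ is a large constant independent of $N$. Our maps are
\begin{equation}\label{eq_F}
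F(z,w):=\Gamma^t(z)+\sum_{j=2}^kw_jV_j(z)+\sum_{j=2}^kw_j^dAe_j+E(z,w).
\end{equation}
Here $|t|<16$, and $E$ is any homogeneous polynomial map of degree $d$ with $\|E(Z)\|<e^{-N}$ on $\{\|Z\|_*=1\}$. These maps $F$ form a convex open set.

Let $\Phi(z,w):=(p^m,q^m,w_2^d,\dots,w_k^d)$. We have
\begin{equation}\label{eq_close}
\|\Phi(Z)\|\asymp\|Z\|_*^d,\qquad F(Z)=A\Phi(Z)+o(\|Z\|_*^d).
\end{equation}
So for $N$ large, each $F$ induces an endomorphism $f$ of $\P^k$. These endomorphisms form a connected open set $\Vc\subset\Hc_d$. Let $f_t$ be the one obtained with $E=0$.

For $1\leq j\leq k$, consider the projective subspace $L_j:=\{w_i=0\text{ for }i>j\}$ and its neighbourhood
$$U_j:=\Big\{|w_i|<\tfrac12\|(z,w_2,\dots,w_j)\|_*\ \text{ for all }i>j\Big\}.$$
We have $U_1\subset\dots\subset U_k=\P^k$. By (\ref{eq_close}), $f(\overline U_j)$ lies within distance $o(1)$ of $L_j$. So each $U_j$ is a trapping region for every $f\in\Vc$. The set $U:=U_1$ satisfies the geometric condition of the Introduction, with $L=L_1$ and $I=\{z=0\}$. Let $\Ac_0$ denote its attracting set.


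\section{Quasi-attractor}\label{section_quasi}

This section contains the proof of Theorem \ref{th_quasi}. Let $f\in\Vc$. We first locate the H\'enon map inside $f$. On the chart $\{z_0\neq0\}$, define affine coordinates $(x,y,v)$ by
$$\zeta=\frac{z_1}{z_0}=\frac{\mu x}{N},\qquad\frac{w}{z_0}=\delta\mu\,(y,v),$$
and let $\pi(x,y,v):=(x,y)$. Put $r_0:=2\delta/\mu$ and
$$\Sigma:=U\cap\{|\zeta|\leq2\delta/N\}=U\cap\{|x|\leq r_0\}.$$
This set contains $\D_{10}^k$ for $N$ large.

\begin{lemma}\label{lemma_slab}
\begin{enumerate}
\item On $\Sigma$, the image $(x',y',v'):=f(x,y,v)$ satisfies
\begin{gather*}
x'=(1+o(1))P_t\big((1+o(1))x\big)-(2+o(1))y+o(1),\\
y'=(1+o(1))x+o(1),\qquad v'=o(1).
\end{gather*}
\item On $f(U)\cap\Sigma$ we have $|y|\leq r_0$.
\item If $M\in U$ and $f(M)\in\D_3^2\times\C^{k-2}$, then $M\in\Sigma$, $v(f(M))=o(1)$ and
$$\pi(M)=h_t^{-1}(\pi(f(M)))+o(1).$$
\end{enumerate}
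\end{lemma}
\begin{proof}
Normalize $\|z\|_*=1$. On $U$, the last two terms of (\ref{eq_F}) are $O(e^{-N})$, and $F=\Gamma^t+O(\delta^{-2}/N)$. Put $s:=q/p=g(\zeta)$.

1. On $\Sigma$ we can write $\zeta=\slem u$ with $u=O(\delta/N)$. So $s=\slem(Nu)=(1+o(1))\mu x=o(1)$. Lemma \ref{lemma_phi} and Cauchy's estimates give $\phi/p^m=O(s)$. Therefore
$$F_0/p^m=1+o(1),\qquad F_2/p^m=(1+o(1))\delta s+O(\delta^{-2}/N),$$
and $F_j/p^m=O(\delta^{-2}/N)$ for $j\geq3$. Since $\delta^{-3}/N=o(\mu)$, this gives the formulas for $y'$ and $v'$. On $\Sigma$ we also have $\beta_3=0$ and
$$\frac{z_0\beta_2\Xi_1}{p^m}=-\frac{\slem'(u)\slem'(Nu)R_1(1,s)}{\delta N(1+2\zeta^3)}=-\frac{1+o(1)}{\delta N}.$$
By (\ref{eq_V}),
$$F_1/p^m=\frac{\mu}{N}\big(P_t(s/\mu)-(2+o(1))y\big)+O(\delta^{-2}N^{-2}),$$
which gives the formula for $x'$.

2 and 3. Assume that $M\in U$ and $f(M)\in\Sigma$, and write $\zeta(M)=\slem u$. Since $(F_0,F_1)=(p^m,q^m)+O(\mu)$, we have $s=O(\mu^{1/m})=o(\delta)$ at $M$. The point $u$ is at distance $O(|s|/N)$ from a zero $c$ of $q$. Hence
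$$F_2/F_0=\delta^2\big((\phi/p^m)(c)+o(1)\big).$$
By Lemma \ref{lemma_phi}, $(\phi/p^m)(c)$ is 0 or 1, so $|y(f(M))|\leq r_0$. If $|y(f(M))|<3$, this value must be 0. Then $\slem c=0$ and $\zeta(M)=o(\delta/N)$, so $M\in\Sigma$. The first assertion now gives $v'=o(1)$, then $x=y'+o(1)$, and finally $2y=P_t(y')-x'+o(1)$.
\end{proof}

In particular, $f=H_t+o(1)$ on $\D_{10}^k$. So $\Vc$ and $(f_t)$ satisfy the hypotheses of Proposition \ref{prop_local}, with $\epsilon$ as small as we wish. We take $M_f$, $\sigma_f$ and $\Uc$ from that proposition.

\begin{proposition}\label{prop_isolated}
Let $\Oc\subset\D_{5/2}^k$ be a cycle of index $2$ of $f\in\Vc$. Then $\Oc$ is not attainable from any point of $\Ac_0\setminus\Oc$. In particular, $\Oc$ is a chain recurrence class.
\end{proposition}
\begin{proof}
Let $C\geq1$ be a common Lipschitz constant for the maps $h_t^{-1}$ on a polydisc containing $\D_3^2$ and all the sets $h_t(\D_3^2)$. Consider the cone
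$$\Kc:=\{10\,C\|(x,y)\|\leq\|v\|\},$$
which is $\{0\}$ if $k=2$. Call a pair $(M,M_0)$ {\it vertical} if $M\in\Ac_0\cap\D_3^k$, $M_0\in\Oc$ and $M-M_0\in\Kc$. Given such a pair, let $M^-\in\Ac_0$ and $M_0^-\in\Oc$ be any preimages of $M$ and $M_0$. They exist because $f(\Ac_0)=\Ac_0$. We claim that $(M^-,M_0^-)$ is vertical and that $\|M^--M_0^-\|\geq2\|M-M_0\|$.

By the third part of Lemma \ref{lemma_slab}, $\|v\|<1$ at $M$ and at $M_0$. Hence $\|\pi(M-M_0)\|\leq1/(5C)$, and the same lemma gives $\|\pi(M^--M_0^-)\|<1/2$. Thus $\pi(M^-)\in\D_3^2$. As $M^-\in f(U)$, we also have $\|v(M^-)\|<1$, so $M^-\in\D_3^k$. On this polydisc $f-H_t$ is $o(1)$-Lipschitz. It follows that
$$\|M-M_0\|=\|v(M)-v(M_0)\|\leq o(1)\|M^--M_0^-\|$$
and
$$\|\pi(M^--M_0^-)\|\leq C\|M-M_0\|+o(1)\|M^--M_0^-\|\leq o(1)\|M^--M_0^-\|.$$
This proves the claim.

Iterating the claim in the bounded set $\D_3^k$, we see that $M=M_0$ for every vertical pair. Applying it to $(M_0,M_0)$, we then get $f^{-1}(\Oc)\cap\Ac_0=\Oc$. By Lemma \ref{lemma_multiplier}, a small local stable manifold of each $M_0\in\Oc$ is contained in $M_0+\Kc$. Therefore the points of $\Oc$ are the only points of $\Ac_0$ whose orbits converge to $\Oc$.

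Suppose that $\Oc$ is attainable from $M\in\Ac_0\setminus\Oc$. Since $\Oc$ is hyperbolic, it has an open neighbourhood $V$, with $M\notin V$, such that all orbits staying in $\overline V$ converge to $\Oc$. Take pseudo-orbits from $M$ to $\Oc$ with errors tending to 0, and continue them along $\Oc$. Let $M'$ be a limit of their last points outside $V$. Each $f^n(U)$ is a trapping region, so $M'\in\Ac_0\setminus V$. The orbit of $f(M')$ stays in $\overline V$, hence converges to $\Oc$. This is a contradiction. The last assertion follows because every point attainable from $\Oc$ belongs to $\Ac_0$.
\end{proof}

The next result connects the small H\'enon map with the global dynamics. We use the following form of Ahlfors' islands theorem, see \cite{Bergweiler}. If $\varphi$ is a non-constant meromorphic function on $\C$, and three Jordan domains in $\P^1$ have disjoint closures, then the preimage by $\varphi$ of one of them has a bounded component.

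\begin{proposition}\label{prop_capture}
Let $V\subset U$ be an open set on which the iterates of $f\in\Vc$ are not normal. Then $M_f$ belongs to the closure $X$ of $\bigcup_{n\geq1}f^n(V)$.
\end{proposition}
\begin{proof}
We have $f(X)\subset X\subset U$. The Brody-Zalcman rescaling lemma gives a non-constant holomorphic map $\eta:\C\to X$. Put $\eta_n:=f^n\circ\eta$. An {\it $r$-island} of $\eta_n$ is a bounded open set $D\subset\C$ such that $\eta_n(\overline D)\subset\Sigma\cap\{|y|\leq r\}$, and such that $x\circ\eta_n$ has modulus $r$ on $\partial D$ and vanishes somewhere in $D$.

By Liouville's theorem, $\zeta\circ\eta$ is not constant. The critical values of $g$ lie on the unit circle, so $\{|g|<1/2\}$ is a union of $N^2$ Jordan domains with disjoint closures. Hence $\{|g\circ\zeta\circ\eta|<1/2\}$ has a bounded component. On its closure, $\zeta\circ\eta_1=(g\circ\zeta\circ\eta)^m+o(1)$, so $\zeta\circ\eta_1$ has a zero there. By the second part of Lemma \ref{lemma_slab}, the subset of this component where $|\zeta\circ\eta_1|<2\delta/N$ is an $r_0$-island of $\eta_1$.

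Let $D$ be an $r$-island of $\eta_n$ with $3.6\leq r\leq r_0$. Put $r':=\max(3,r/2)$ and $D':=D\cap\{|x\circ\eta_n|<r'\}$. By Lemma \ref{lemma_slab} and (\ref{eq_growth}), we have $|x\circ\eta_{n+1}|\geq40r$ on $\partial D'$. At a zero of $x\circ\eta_n$ we have $|x\circ\eta_{n+1}|\leq3r$, since $|P_t(0)|<\lambda^{-2}$. By the minimum principle, $x\circ\eta_{n+1}$ has a zero in $D'$. On $\overline{D'}$ we also have $|y\circ\eta_{n+1}|\leq1.2r'$ and $v\circ\eta_{n+1}=o(1)$. Thus $D'\cap\{|x\circ\eta_{n+1}|<1.2r'\}$ is an island of $\eta_{n+1}$ of radius $\max(3.6,\,0.6r)$.

After finitely many steps, we get a $3.6$-island of some $\eta_n$ on which $\|v\circ\eta_n\|<1$. By Rouch\'e's theorem, $(x-\sigma_f(\by))\circ\eta_n$ has a zero. So $X$ meets the graph of $\sigma_f$, and hence contains $M_f$.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{th_quasi}.}
Let $f\in\Uc$, and let $\Ac$ be an attracting set with trapping region $W$. We first show that $\Ac$ contains the support of $\tau$ if and only if it contains $M_f$.

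If $\Ac$ contains the support of $\tau$, then $W\cap U$ contains the support of $\nu$, and so meets the support of $T$. By Proposition \ref{prop_capture}, $M_f\in\overline{f(W)}\subset W$. Being fixed, $M_f$ belongs to $\Ac$. Conversely, assume that $M_f\in\Ac$. Averaging the lines close to $L$, we get a smooth positive closed form $R$, with compact support in $U$, which is strictly positive near $L$ and independent of $N$. For $N$ large it is strictly positive at $M_f$. This point lies in the support of $T$, as it has an expanding multiplier. Let $\varphi\geq0$ be a continuous function supported in $W$ and positive at $M_f$. Then $\langle R\wedge T,\varphi\rangle>0$, and (\ref{eq_dinh}) shows that $\tau$ is supported in $\Ac$.

So $K_f$ is the intersection of the attracting sets containing $M_f$. Two trapping regions containing $M_f$ intersect in a trapping region. By Lindel\"of's property, $K_f$ is therefore the intersection of a decreasing sequence of attracting sets. For each $r>0$, the ends of the $r$-pseudo-orbits starting at $M_f$ form a trapping region containing $M_f$. Hence every point of $K_f$ is attainable from $M_f$.

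Assume now that $f$ is generic. By Proposition \ref{prop_local}, any trapping region containing $M_f$ meets infinitely many cycles of index 2 in $\D_{5/2}^k\setminus\{M_f\}$. These cycles lie in its attracting set. By Proposition \ref{prop_isolated}, they are chain recurrence classes and are not attainable from $M_f$. So they are disjoint from $K_f$, which is thus not an attracting set.
\hfill$\square$


\section{Absence of attractors}\label{section_none}

We turn to Theorem \ref{th_none} and assume that $k\geq3$. This hypothesis is needed to use both terms of the identity (\ref{eq_beta}).

\begin{proposition}\label{prop_area}
For $f\in\Vc$ and $M\in U$, the norm of $\bigwedge^2Df^n(M)$ tends to infinity.
\end{proposition}
\begin{proof}
If $Z_1,Z_2\in\C^{k+1}$ represent tangent vectors at $[Z]$, we represent their exterior product by $Z\wedge Z_1\wedge Z_2$. This element is homogeneous of degree 3 in the choice of $Z$. Its norm is comparable to that of the bivector when $\|Z\|\asymp1$. For a bivector $\xi$ at a point of $U$, let $\xi_j$ be the coefficient of $e_0\wedge e_1\wedge e_j$ in this representation. Then
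$$\Omega(\xi):=\beta_2(z)\xi_2+\beta_3(z)\xi_3$$
defines a bounded smooth $(2,0)$-form on $U$, independent of $N$.

We use coordinates in which $z=(1,\zeta)$ or $z=(-\zeta,1)$, with $|\zeta|\leq1$ at $M$. In both cases $z\wedge\partial_\zeta z=e_0\wedge e_1$, so $\Omega=d\zeta\wedge(\beta_2dw_2+\beta_3dw_3)$. There is a disc $D$ centered at $\zeta(M)$, of radius $\asymp\ell$, on which $\ell$ varies by a bounded factor and one of $|p|_*,|q|_*$ is $\asymp1$. Suppose that it is $|p|_*$; the other case is identical. We indicate division by $p^m$ with a hat.

On $D\times\{\|w\|<\frac23\|z(M)\|_*\}$ we have $\widehat\Gamma=O(1)$ and $\widehat F-\widehat\Gamma=O(\mu)$, and the last two terms of (\ref{eq_F}) contribute $O(e^{-N})$. Cauchy's estimates and (\ref{eq_V}) give, at $M$,
\begin{gather*}
\partial_\zeta\widehat\Gamma=O(1/\ell),\qquad\partial_\zeta(\widehat F-\widehat\Gamma)=O(\mu/\ell),\\
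\partial_{w_j}\widehat F=2\beta_j\widehat\Xi+O(\delta^{-2}\ell/N)=O(\delta^{-2}\ell).
\end{gather*}
Since $\theta\wedge\theta'=\omega\,e_0\wedge e_1$, Proposition \ref{prop_wedge} and homogeneity give $\widehat\Gamma\wedge\partial_\zeta\widehat\Gamma\wedge\widehat\Xi=\bY(\widehat\Gamma)+O(\delta)$. As $\mu\delta^{-2}\to0$, we obtain
$$\widehat F\wedge\partial_\zeta\widehat F\wedge\partial_{w_j}\widehat F=2\beta_j(z)\bY(\widehat F)+o(1),\qquad
\widehat F\wedge\partial_{w_i}\widehat F\wedge\partial_{w_j}\widehat F=o(1).$$
In other words, $f_*\xi$ is represented at $\widehat F$ by $2\Omega(\xi)\bY(\widehat F)+o(\|\xi\|)$. By (\ref{eq_beta}), there is a constant $C$, independent of $N$ and $M$, such that
$$\Omega(f_*\xi)=2\Omega(\xi)+o(\|\xi\|),\qquad\|f_*\xi\|\leq C|\Omega(\xi)|+o(\|\xi\|).$$
Increasing $C$, we may assume that the cone $\{\|\xi\|\leq C|\Omega(\xi)|\}$ is non-trivial at every point of $U$. For $N$ large, this field of cones is invariant, and on it $|\Omega(f_*\xi)|\geq\frac32|\Omega(\xi)|$.
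\end{proof}

It remains to control the dynamics outside $U$.

\begin{proposition}\label{prop_basin}
For $f\in\Vc$, the forward orbit of every non-empty open set $V\subset\P^k$ meets $U$.
\end{proposition}
\begin{proof}
Let $j$ be the least index such that this orbit meets $U_j$, and suppose that $j\geq2$. Since $f$ is open, we can replace $V$ by an open set whose whole orbit lies in $f(U_j)\setminus U_{j-1}$. In the chart $\{w_j=1\}$, use the coordinates $\xi:=(z,w_2,\dots,w_{j-1})\in\C^j$ and $\eta:=(w_{j+1},\dots,w_k)$. On $f(U_j)\setminus U_{j-1}$ we have $\|\xi\|_*\leq2$ and $\eta=o(1)$. Fix a constant $C$ such that $\|\xi\|_*\leq2$ implies $\|\xi\|\leq C$.

The map $A\Phi$ induces an endomorphism $f_j^0$ of $L_j$. The critical values of $\zeta\mapsto g(\zeta)^m$ lie in $\{0,1,\infty\}$. So those of $\Phi$ on $L_j$ lie in
$$\{z_0z_1(z_0-z_1)w_2\cdots w_j=0\}.$$
When $B$ is large, $A^{-1}$ sends the polydisc $\D_{10C}^j\subset L_j$ into a small neighbourhood of $[e_0-e_1+e_2+\dots+e_j]$, which avoids this hypersurface. Hence $f_j^0$ is a trivial covering over $\D_{10C}^j$. On the image of any inverse branch $\varphi$ we have $\|z\|_*^d\asymp|w_2|^d\asymp\dots\asymp|w_j|^d$, and so $\|\xi\|_*\leq2$. By Cauchy's estimates, $\|D\varphi\|\leq1/8$ on $\D_{2C}^j$. Moreover, (\ref{eq_close}) gives
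$$f(\varphi(\xi'),\eta)=(\xi',0)+o(1)\qquad\text{on }\D_{10C}^j\times\D_{1/2}^{k-j}.$$
The same estimate holds for the derivatives on $\D_{2C}^j\times\D_{1/4}^{k-j}$.

Let $(\xi,\eta)$ be in the orbit of $V$. By (\ref{eq_close}), $f(\xi,\eta)$ is within $o(1)$ of $f_j^0(\xi)$. So $\xi=\varphi(\xi')$ for some branch $\varphi$ and some $\xi'\in\D_{2C}^j$. It follows that, along the orbit of $V$, the differential $Df$ preserves the cone $\{\|\dot\eta\|\leq\|\dot\xi\|\}$ and multiplies norms in it by at least 2. But the iterates are uniformly bounded on $V$ in our chart. This contradicts Cauchy's estimates.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{th_none}.}
Let $f\in\Uc$. By Proposition \ref{prop_area}, the iterates are not normal on any non-empty open subset of $U$. Propositions \ref{prop_basin} and \ref{prop_capture} then show that the forward orbit of every non-empty open set of $\P^k$ has $M_f$ in its closure. Hence every trapping region contains $M_f$, and its basin is open and dense.

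So $K_f$ is contained in every attracting set, and it is the unique minimal quasi-attractor. Write it as the intersection of a decreasing sequence of attracting sets. The intersection of their basins is residual, and the orbits of its points converge to $K_f$.

Finally, suppose that $f$ has an attractor $\Ac$, and let $M\in\Ac$ have a dense orbit in $\Ac$. Since $M$ has a preimage in $\Ac$, it is recurrent, so its $\omega$-limit set is $\Ac$. As $M_f\in\Ac$, the orbit of $M$ enters every trapping region. Thus $\Ac$ lies in every attracting set, and $\Ac=K_f$. By Theorem \ref{th_quasi}, this is impossible for generic $f\in\Uc$.
\hfill$\square$


\section{Remarks and questions}\label{section_remarks}

For generic $f\in\Uc$, we obtain a strictly decreasing infinite sequence of attracting sets, all carrying the same current $\tau$ and the same measure $\nu$. So the stabilization of attracting currents proved in \cite{Taflin1} has no counterpart for the sets.

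When $k=2$, cycles of index 2 are repelling. An attracting set which contains a repelling cycle contains a neighbourhood of it. So for generic $f\in\Uc$, every attracting set containing $K_f$ has non-empty interior. This agrees with Taflin's observation \cite{Taflin1} that, in any such example in $\P^2$, the approximating attracting sets have Hausdorff dimension at least 3.

We have not proved Theorem \ref{th_none} in dimension 2. Proposition \ref{prop_area} is false there, because the critical curve crosses $U$, and we cannot exclude that $K_f$ contains attracting cycles.

\medskip

\noindent
{\bf Questions. 1.} Does every endomorphism of $\P^2$ have an attractor?

{\bf 2.} For $k\geq3$ and generic $f\in\Uc$, is $K_f$ equal to the support of $\tau$? Does it contain a dense orbit?

{\bf 3.} Can the maps without attractors form a set of positive Lebesgue measure in $\Hc_d$, or even contain an open set?


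\appendix

\section{Estimates for theta functions}\label{appendix}

We prove the two lemmas used in Section \ref{section_construction}, with the notation of that section. They are equivariant versions of classical formulas for Gaussian weights, see \cite{BA,SW}. For real $n>0$, put $G_n(u,c):=e^{2n\kappa\bar c(u-c)}$. Then
\begin{equation}\label{eq_gauss}
|G_n(u,c)|=e^{n\kappa(|u|^2-|c|^2-|u-c|^2)}.
\end{equation}
If $\alpha(u)=\pm u+c_0$ belongs to $\Gc$, then $|j_\alpha(u)|=e^{\kappa(|\alpha(u)|^2-|u|^2)}$. So $j_\alpha$ is a constant multiple of $e^{\pm2\kappa\bar c_0u}$, and
\begin{equation}\label{eq_equiv}
G_n(\alpha(u),\alpha(c))=G_n(u,c)\,\big(j_\alpha(u)/j_\alpha(c)\big)^n,
\end{equation}
where the power is the branch equal to 1 for $u=c$.

\begin{lemma}\label{lemma_dbar}
Let $h$ be a smooth odd section of degree $n>0$. There is a smooth even section $Q$ of degree $n$ such that $\partial Q/\partial\bar u=h$ and $|Q|_*\leq\sqrt{\pi/(n\kappa)}\,\sup|h|_*$.
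\end{lemma}
\begin{proof}
Integrating with respect to the Lebesgue measure, put
$$Q(u):=\frac1\pi\int_\C\frac{G_n(u,c)}{u-c}\,h(c)\,d{\rm Leb}(c).$$
The bound follows from (\ref{eq_gauss}). The kernel $G_n$ is holomorphic in $u$ and equals 1 on the diagonal, so $\partial Q/\partial\bar u=h$. By (\ref{eq_equiv}) and a change of variable, $Q$ is an even section.
\end{proof}

\begin{lemma}\label{lemma_interpolation}
Let $\vartheta$ be an entire function with simple zeros such that $\vartheta^2$ is an even section of degree $r\geq1$. Let $n>r/2$ be an integer. Let $h$ be a function on the zero set of $u\mapsto\vartheta(Nu)$ which transforms under $\Gc$ like an odd section of degree $nN^2$. Then $h$ extends to a holomorphic odd section $Q$ of degree $nN^2$ with $|Q|_*\leq C\sup|h|_*$, where $C$ depends only on $\vartheta$ and $n$.
\end{lemma}
\begin{proof}
Put $n':=(n-r/2)N^2$. For each zero $c$ of $\vartheta(Nu)$, define
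$$E_c(u):=\frac{\vartheta(Nu)}{\vartheta'(Nc)\,(Nu-Nc)}\,G_{n'}(u,c),\qquad\text{and set}\qquad Q:=\sum_ch(c)E_c.$$
The function $|\vartheta(u)|e^{-r\kappa|u|^2/2}$ is periodic and is comparable to the distance from $u$ to the zeros of $\vartheta$. By (\ref{eq_gauss}), the norm of $h(c)E_c$ at $u$ is therefore at most a constant times
$$|h(c)|_*\,e^{-(n-r/2)\kappa|Nu-Nc|^2}.$$
The points $Nc$ run over finitely many translates of a fixed lattice. So the series converges locally uniformly and satisfies the required bound. It extends $h$, because $E_c$ equals 1 at $c$ and vanishes at the other zeros. Finally, $\vartheta(Nu)^2$ is an even section of degree $rN^2$. With (\ref{eq_equiv}), this gives
$$E_{\alpha(c)}(\alpha(u))=E_c(u)\,\big(j_\alpha(u)/j_\alpha(c)\big)^{nN^2},$$
so $Q$ is an odd section.
\end{proof}


\end{document}
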